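# A proof of Casson's conjecture on the volume of angle structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every angle structure on every ideal triangulation of a cusped hyperbolic 3-manifold has volume at most the hyperbolic volume. Zero angles are allowed, and equality holds only for the dihedral angles of the complete metric. As consequences, we bound the limiting energy of Luo's combinatorial curvature flow and obtain a sharp lower bound on volume from any veering triangulation.

## 1. Introduction

Let $M$ be a complete noncompact hyperbolic 3-manifold of finite volume. Let $T$ be a topological ideal triangulation of $M$ with $N$ tetrahedra. A *corner* is a pair of opposite edges of a tetrahedron. For $x\in\mathbb C^{3N}$, indexed by corners, let $c_f(x)$ be the sum of the $x_j$ around the edge $f$.

An *angle structure* is a vector $\theta\in[0,\pi]^{3N}$ with sum $\pi$ in each tetrahedron and $c_f(\theta)=2\pi$ for each edge. Its volume is
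$$V(\theta)=\sum_j\Lambda(\theta_j),\qquad \Lambda(x)=-\int_0^x\log(2\sin t)\,dt .$$

Call $T$ *weakly geometric* if its edges are essential and, when $T$ is straightened in the hyperbolic metric, no tetrahedron is negatively oriented and the dihedral angles form an angle structure. Call it *geometric* if, in addition, no tetrahedron is flat.

Casson and Rivin proposed finding the hyperbolic metric by maximizing $V$. Luo [L04] introduced the dual curvature flow for manifolds with geodesic boundary, and asked what the variational problem yields on an arbitrary triangulation with an angle structure. His §3.2 points out the parallel with the cusped case. There the basic question is **Casson's conjecture**: $V(\theta)\le\operatorname{Vol}(M)$, whether or not $T$ is geometric. See [FG11, §6.4], [P, Conjecture 9.22] and [BW, Conjecture 1.18].

**Previous results.** Casson and Rivin proved the inequality for geometric $T$ [R, FG11]. Luo extended it to geodesic triangulations with flat tetrahedra [L10]. Ben Aribi and Wong [BW] related the conjecture to the decay of state integrals. Ge [Ge] recently proved that every $M$ has a geometric triangulation, and noted that this does not give the inequality on other triangulations.

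**Theorem 1.** *Every angle structure $\theta$ on every ideal triangulation $T$ of $M$ satisfies*
$$V(\theta)\le\operatorname{Vol}(M).$$
*Equality holds if and only if $T$ is weakly geometric and $\theta$ is its vector of dihedral angles.*

We do not assume that $T$ has a strictly positive angle structure. We treat cusped manifolds only, and do not prove the analogue for hyperideal tetrahedra.

The cusped version of Luo's flow is $dl_f/dt=K_f$, where $l_f$ is a decorated edge length and $K_f$ is the curvature at $f$. Extended through flat tetrahedra, it is the negative gradient flow of the convex function $H=2\,\mathrm{vol}-\sum_fK_fl_f$ [LY, FGH, X].

**Corollary 2.** *On any $T$ and from any initial lengths, $H$ decreases along the extended flow to a limit in $[-\infty,\,2\operatorname{Vol}(M)]$. The limit is $2\operatorname{Vol}(M)$ exactly when $T$ is weakly geometric.*

**Corollary 3.** *If $M$ has a veering triangulation with $n$ hinge tetrahedra, then $\operatorname{Vol}(M)\ge n\,v_3$, where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron.*

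Corollary 3 is sharp for the figure-eight knot complement. Worden [Wo] observed that it would follow from Casson's conjecture, because Futer and Guéritaud [FG13] construct an angle structure in which every hinge tetrahedron is regular.

**Method.** We use a state integral depending on a small parameter $h>0$. An angle structure $\theta$ bounds it by roughly $e^{-V(\theta)/h}$. On a geometric triangulation it has size $e^{-\operatorname{Vol}(M)/h}$. We would like to compare the two along a sequence of Pachner moves.

The obstacle is that the intermediate triangulations need not have angle structures, so their integrals may diverge. The integrals do continue meromorphically in auxiliary variables $u$. However, the point we need, $u=0$, could be a singularity like that of $u_1/(u_1+u_2)$.

The new step is to construct a finite difference operator, with formal power series coefficients, that isolates the contribution of the hyperbolic structure. Applying it removes the singularity, and the value at $u=0$ can then be carried through the moves.

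The integrand and its pentagon identity come from Kashaev, Luo and Vartanov [KLV]; see [Q1, Q2] for recent related work. Continuation in the edge angles is an idea of Garoufalidis and Kashaev [GK]. Our difference equations are a form of Dimofte's quantized gluing equations [D].

## 2. Triangulations

An ideal triangulation is *essential* if every edge lifts to an arc joining distinct cusps of the universal cover. We use three known results.

* A triangulation with an angle structure, with zero angles allowed, is essential [HRST].
* Some finite cover of $M$ has a geometric triangulation [LST].
* If two essential triangulations of $M$ each admit a 2–3 move to an essential triangulation, then they are connected by 2–3 and 3–2 moves through essential triangulations [KSS].

Theorem 1 is unaffected by passing to finite covers. So assume that $M$ is oriented and has a geometric triangulation $T_0$.

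In the universal cover, a tetrahedron of an essential triangulation has four distinct vertices, so it is not glued to itself. By residual finiteness we may assume that no tetrahedron of $T$ or $T_0$ is glued to itself. In each triangulation, some two adjacent lifted tetrahedra have five distinct vertices, since there are infinitely many cusps upstairs. Thus [KSS] applies, and **$T$ is joined to $T_0$ by 2–3 and 3–2 moves through essential triangulations.** All triangulations below lie on this path. Write $v=\operatorname{Vol}(M)$.

### Hyperbolic data

Let $L\subset\mathbb Z^{3N}$ be the lattice of vectors with sum zero in each tetrahedron. Its rank is $r=2N$. The sublattice
$$W=\{k\in L:\ c_f(k)=0\text{ for all }f\}$$
is a direct summand.

Fix horoballs at the cusps and straighten the triangulation. Each edge $f$ has a signed length $l_f$ between horoballs. Each corner $j=\{f,f'\}$ has a shape $z_j\in\mathbb C\setminus\{0,1\}$. Put
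$$\gamma_j=\arg z_j\in\mathbb R/2\pi\mathbb Z,\qquad \tau_j=e^{(l_f+l_{f'})/2}.$$
In a tetrahedron, $z_1=e^{i\gamma_1}\tau_2/\tau_3$ and $z_1+z_2^{-1}=1$. Hence, for any ordering of its corners,
$$\tau_3=e^{\pm i\gamma_1}\tau_2+e^{\mp i\gamma_2}\tau_1. \tag{2.1}$$
For $k\in L$ we have
$$\tau^k:=\prod_j\tau_j^{k_j}=\exp\Big(\tfrac12\sum_fc_f(k)l_f\Big).$$
In particular $\tau^k=1$ for $k\in W$.

A *lift* of $\gamma$ is a real representative with sum $\pi$ in each tetrahedron and sum $2\pi$ around each edge. It need not be positive. On $T_0$ we take the actual dihedral angles.

### The 2–3 move

Suppose $T_3$ is obtained from $T_2$ by a 2–3 move, with new edge $\mathsf e$. Subscripts $2,3$ will indicate the triangulation. Denote the corner coordinates in the three new tetrahedra by $(a_i,b_i,c_i)$, with $c_i$ at $\mathsf e$. With the usual labelling, angles on $T_3$ determine angles on $T_2$ through the linear map
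$$\varphi:(a_i,b_i,c_i)_{i=1}^3\longmapsto(a_i+b_j)_{i\ne j},$$
extended by the identity on the other tetrahedra. The two old tetrahedra receive $(a_1+b_2,a_2+b_3,a_3+b_1)$ and $(a_2+b_1,a_3+b_2,a_1+b_3)$.

Let $L'=\{k\in L_3:c_{\mathsf e}(k)=0\}$. The map $\varphi:L'\to L_2$ is onto and preserves $c_f$ for $f\neq\mathsf e$. Its kernel is generated by the vector $w$ with $(a_i,b_i,c_i)=(1,-1,0)$ for each $i$. Thus $W_3$ is the preimage of $W_2$ in $L'$.

The map $\varphi$ sends lifts to lifts. Every lift on $T_2$ arises in this way: choose representatives on $T_3$ with the correct sums in the tetrahedra and at $\mathsf e$, and correct them by an element of $2\pi L'$. Starting from $T_0$, we can therefore fix compatible lifts along the whole path. We denote them again by $\gamma$.

We will need two congruences modulo 2:
$$k\cdot w\equiv c_{\mathsf e}(k)\quad(k\in L_3),\qquad k\cdot k'\equiv\varphi k\cdot\varphi k'\quad(k,k'\in L'). \tag{2.2}$$
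The first is immediate. The two sides of the second differ modulo 2 by $(\sum a_i)(\sum b_i')+(\sum b_i)(\sum a_i')$. This is even because $\sum a_i=-\sum b_i$ on $L'$.

**Lemma 4.** *Let $\xi\in W\otimes\mathbb R$, and let $\dot l$ be a real vector indexed by edges. Suppose (2.1) holds to first order along $(\gamma+t\xi,\ l+t\dot l)$. Then all shapes are constant to first order. Equivalently, $\xi=0$ and $\sum_fc_f(k)\dot l_f=0$ for all $k\in L$.*

*Proof.* On $T_0$, equation (2.1) says that $\tau_j$ is proportional to $\sin\gamma_j$ within each tetrahedron. Hence
$$\tfrac12\sum_f c_f(k)\dot l_f=\sum_j k_j\xi_j\cot\gamma_j\qquad(k\in L\otimes\mathbb R).$$
Taking $k=\xi$ gives $\sum\xi_j^2\cot\gamma_j=0$. This form is the negative Hessian of $V$, which is positive definite on $L\otimes\mathbb R$ [R]. So $\xi=0$, and the lemma holds on $T_0$.

In general, the data describe first-order deformations of the decorated tetrahedra, with matching edge lengths and constant angle sums. Such a deformation on $T_2$ deforms the five decorated vertices of the bipyramid, and so induces one on $T_3$.

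Conversely, for a deformation on $T_3$ the holonomy around $\mathsf e$ is trivial to first order. It has no translation part because the horoballs match, and no rotation part because the angle sum is constant. So this deformation also comes from the five decorated vertices, and induces one on $T_2$. On either side, the shapes in the bipyramid are constant exactly when the five points are constant up to isometry. The lemma therefore propagates along the path. ∎

## 3. The tetrahedral weight

Let $h>0$ and $Q=\pi+h$. The double sine function $S$ is defined for $0<\operatorname{Re}x<Q$ by
$$\log S(x)=\int_0^\infty\left(\frac{\sinh((Q-2x)t)}{2\sinh(ht)\sinh(\pi t)}-\frac{Q-2x}{2\pi ht}\right)\frac{dt}{t}.$$
In the usual notation, $S(x)=S_b(x/\pi b)$ with $h=\pi b^2$. We use the following standard facts [Ru, KLV]. The function $S$ is meromorphic, and
$$S(x+h)=2\sin x\;S(x),\qquad S(x)S(Q-x)=1. \tag{3.1}$$
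For fixed $h$, locally uniformly in $a\in(0,Q)$,
$$\log|S(a+iy)|=(a-Q/2)|y|/h+O(1). \tag{3.2}$$
If the $a_i,b_i$ have positive real parts and $\sum_{i=1}^3(a_i+b_i)=Q$, then
$$\int_{i\mathbb R}\prod_{i=1}^3S(a_i+t)\,S(b_i-t)\,S(Q-a_i-b_i)\,\frac{dt}{i\sqrt{\pi h}}=\prod_{i\ne j}S(a_i+b_j). \tag{3.3}$$
This is the pentagon identity.

Extend $\Lambda$ holomorphically to $0<\operatorname{Re}x<\pi$. If $\operatorname{Re}x\in[\delta,\pi-\delta]$, then
$$\log S(x+h/2)=-\Lambda(x)/h+O(h/\delta+h|x|), \tag{3.4}$$
with an absolute constant. To see this, replace $\sinh(ht)$ by $ht$ in the defining integral. Since $|1/\sinh y-1/y|\le y/6$, the error is at most
$$\frac h{12}\int_0^\infty\frac{|\sinh((\pi-2x)t)|}{\sinh\pi t}\,dt=O(h/\delta+h|x|).$$
The main term has the form $f(x)/h$ with $f(\pi/2)=0$, and (3.1) gives $f'(x)=\log(2\sin x)$.

For a positive triple $\alpha$ with sum $\pi$ and a real triple $y$ with sum $0$, put
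$$G_\alpha(y)=\operatorname{Re}\sum_j\Lambda(\alpha_j+iy_j).$$
We have $\partial_y\operatorname{Re}\Lambda(a+iy)=\arg\sin(a+iy)$, so $\operatorname{Re}\Lambda(a+iy)=(\pi/2-a)|y|+O(1)$. Consequently
$$G_\alpha(y)=\alpha_2|y_1|+\alpha_1|y_2|+O(1)\qquad\text{if }y_1y_2\ge0, \tag{3.5}$$
and likewise after permuting the indices.

**Lemma 5.** *Suppose $\delta_1+\delta_2+\delta_3=0$ and $|\delta_j|<\alpha_j$. Then*
$$G_\alpha(y)\ge\tfrac12\big(V(\alpha+\delta)+V(\alpha-\delta)\big)+\delta_1y_2-\delta_2y_1 .$$
*Moreover, $G_\alpha$ has its unique minimum at $y=0$.*

*Proof.* By (3.5), the function $G_\alpha(y)-\delta_1y_2+\delta_2y_1$ attains a minimum $g(\delta)$. Put $x=\alpha+iy$. At a critical point,
$$\delta_j=\arg\sin x_{j+1}-\arg\sin x_{j+2}.$$
The numbers $\zeta_j^\pm=e^{\pm ix_j}\sin x_{j+1}/\sin x_{j+2}$ satisfy $\zeta^\pm_j+1/\zeta^\pm_{j+1}=1$ and have arguments $\pm\alpha_j+\delta_j$. So $\zeta^+$ and $\overline{\zeta^-}$ are the shapes of Euclidean triangles with angles $\alpha+\delta$ and $\alpha-\delta$. Since $|\zeta_j^-/\zeta_j^+|=e^{2y_j}$, the law of sines gives
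$$y_j=\rho_{j+1}-\rho_{j+2},\qquad \rho_j=\tfrac12\log\frac{\sin(\alpha_j-\delta_j)}{\sin(\alpha_j+\delta_j)}.$$
The critical point is therefore unique. It depends smoothly on $\delta$ and equals $0$ when $\delta=0$. Finally,
$$dg=-y_2\,d\delta_1+y_1\,d\delta_2=\sum_j\rho_j\,d\delta_j=\tfrac12\,d\big(V(\alpha+\delta)+V(\alpha-\delta)\big),$$
and $g(0)=V(\alpha)$. ∎

**Lemma 6.** *For every $K$ there is a $K'$ such that the following holds for small $h$. If $\alpha_j\ge K'h$, $\sum\alpha_j=Q$ and $\sum y_j=0$, then*
$$\prod_{j=1}^3|S(\alpha_j+iy_j)|\le h^{-K'}\exp\big(-V(\alpha)/h-K|y|\big).$$

*Proof.* Put $\alpha'_j=\alpha_j-h/3$. On $h\le\operatorname{Re}x\le\pi-h$ we have $\log|2\sin x|=O(\log(1/h)+|\operatorname{Im}x|)$. So (3.4) bounds the product by
$$h^{-C}e^{C|y|}e^{-G_{\alpha'}(y)/h},$$
with $C$ absolute. Apply Lemma 5 with $\delta_1,\delta_2=\pm Ah$, choosing the signs so that the linear term is $Ah(|y_1|+|y_2|)$. Take $A$ large in terms of $K$ and $C$. The modulus of continuity of $\Lambda$ gives $V(\alpha'\pm\delta)=V(\alpha)+O_A(h\log(1/h))$. The lemma follows for large $K'$. ∎

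## 4. The state integral

Choose a basis $k_1,\dots,k_r$ of $L$ such that $k_1,\dots,k_d$ is a basis of $W$. For $s\in\mathbb C^d$ and $u\in\mathbb C^r$, put
$$x=\frac Q\pi\gamma+\sum_{p\le d}s_pk_p+\sum_{p>d}u_pk_p,\qquad I(x)=\prod_{j=1}^{3N}S(x_j).$$
Define
$$Z(u)=\int_{s^0+i\mathbb R^d}I(x)\,\exp\Big(\frac ih\sum_{p\le d}u_ps_p\Big)\prod_{p\le d}\frac{ds_p}{i\sqrt{\pi h}}. \tag{4.1}$$
Here $s^0\in\mathbb R^d$ is chosen so that all $\operatorname{Re}x_j>0$ and the integrand decays exponentially.

By (3.2), these conditions define an open convex set of pairs $(s^0,\operatorname{Re}u)$. Hence $Z$ is independent of $s^0$ and holomorphic on a convex tube $\Omega_h$. The conditions hold, uniformly for small $h$, when all $\operatorname{Re}x_j$ are near $\pi/3$ and $\operatorname{Re}u_1,\dots,\operatorname{Re}u_d$ are near $0$. So there is a fixed nonempty open tube $\Omega$ contained in $\Omega_h$ for all small $h$.

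For $m\in\mathbb Z^r$, write $(\lambda^mF)(u)=F(u+hm)$. Let $n\in\mathbb Z^{3N}$ and $k=\sum\kappa_pk_p\in L$. Replacing $I(x)$ in (4.1) by $e^{in\cdot x}I(x+hk)$, and translating $s$, produces
$$\rho_{n,k}\,\lambda^{m(n,k)}Z,\qquad m(n,k)=(n\cdot k_1,\dots,n\cdot k_d,\ \kappa_{d+1},\dots,\kappa_r). \tag{4.2}$$
Here $\rho_{n,k}$ is $e^{in\cdot\gamma}$ times the exponential of a linear form in $(h,u)$.

We say that a statement holds for *almost all $h$* if it holds for all sufficiently small $h>0$ outside a countable set.

**Lemma 7.**

(a) *For small $h$, $Z$ extends meromorphically to $\mathbb C^r$.*

(b) *For every finite $\Delta\subset\mathbb Z^r$ there is an $m_1\in2\mathbb Z^r$ such that, for almost all $h$, $Z$ is holomorphic at each point of $h(m_1+\Delta)$.*

*Proof.* Let $\mathbb E$ be the integral domain of finite sums $\sum c\,e^{i\omega h}$ with $c\in\mathbb C$ and $\omega\in\mathbb R$. We first show that each nonzero $m_0\in\mathbb Z^r$ gives a recurrence
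$$\sum_{q=0}^{q_1}P_q(h,u)\,Z(u+qhm_0)=0,\qquad P_q\in\mathbb E[e^{\pm iu_1},\dots,e^{\pm iu_r}],\quad P_0P_{q_1}\ne0. \tag{4.3}$$

We use the standard dimension count (compare [WZ]). Consider the $(B+1)^{r+1}$ functions $e^{ia\cdot u}\lambda^{qm_0}Z$, for integers $0\le a_p,q\le B$. Up to a unit of $\mathbb E$, each is obtained by replacing $I(x)$ in (4.1) with $I(x+hk)$ times a monomial in the $r$ variables
$$e^{is_1},\dots,e^{is_d},\ e^{iu_{d+1}},\dots,e^{iu_r}.$$
Both $k$ and the degree of the monomial are $O(B)$.

Divide these replacements by $I(x)$. By (3.1), they have a common denominator $\prod_j\prod_{1\le t\le CB}\sin(x_j-th)$, and their numerators are Laurent polynomials over $\mathbb E$ of degree $O(B)$. They therefore lie in a free $\mathbb E$-module of rank $O(B^r)$, and are linearly dependent for large $B$. After a shift, this gives (4.3) for small $h$ on a slightly smaller tube than $\Omega$.

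For (a), start from a tube over a box. Apply (4.3) in each coordinate direction in turn, solving for the first or the last term. All the recurrences persist under this continuation.

For (b), choose $m_0$ with a positive real multiple in $\Omega$. Write $P_0=\sum c_{\omega,a}e^{i(\omega h+a\cdot u)}$. Choose a vertex $a^*$ of the convex hull of the exponents $a$ that maximizes $a\cdot m_0$. Then choose $m_1\in2\mathbb Z^r$ so that $(a^*-a)\cdot m_1$ is very large for every other exponent $a$.

For all $m\in\Delta$ and all integers $q\ge0$, the exponential sum
$$h\longmapsto P_0\big(h,\ h(m_1+m+qm_0)\big)$$
now has exactly one term of highest frequency. It is thus a nonzero entire function. Discard the countably many zeros of these functions.

For small $h$, the progression $h(m_1+m+qm_0)$, $q\ge0$, has $q_1$ consecutive terms in $\Omega$. Descending induction on $q$, using (4.3), shows that $Z$ is holomorphic at $h(m_1+m)$. ∎

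### The three-term equations

Define
$$\Gamma=\{m(n,k):\ n\equiv k \bmod 2\}\supset2\mathbb Z^r,\qquad \chi(m(n,k))=\tau^k.$$
The character $\chi$ is well defined because $\tau^k=1$ on $W$.

Let $R=\mathbb C\{h,u\}$ be the ring of convergent power series, with maximal ideal $\mathfrak m$. Its completion $\hat R=\mathbb C[[h,u]]$ is faithfully flat over $R$. Let $\mathcal D$ and $\hat{\mathcal D}$ be the rings of **finite** sums $\sum_{m\in\Gamma}g_m\lambda^m$, with coefficients in $R$ and $\hat R$ respectively. Multiplication is given by $\lambda^mg(h,u)=g(h,u+hm)\lambda^m$. These skew Laurent polynomial rings are noetherian. The *symbol*
$$\sigma\Big(\sum g_m\lambda^m\Big)=\sum g_m(0,0)\chi(m)$$
is a ring homomorphism to $\mathbb C$.

In each tetrahedron $x_1+x_2+(x_3-h)=\pi$, so
$$\sin(x_3-h)=e^{\pm ix_1}\sin x_2+e^{\mp ix_2}\sin x_1.$$
By (3.1), this gives
$$I(x)=e^{\pm ix_1}I\big(x+h(0,1,-1)\big)+e^{\mp ix_2}I\big(x+h(1,0,-1)\big). \tag{4.4}$$
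The corresponding shifts lie in $\Gamma$, because adding $(1,1,1)$ to $n$ does not change $m(n,k)$. Through (4.2), we obtain two operators in $\mathcal D$ per tetrahedron that annihilate $Z$. Their symbols vanish by (2.1).

**Lemma 8.** *At $h=u=0$, these $r$ operators, regarded as functions on the torus $\operatorname{Hom}(\Gamma,\mathbb C^*)$, have independent differentials at $\chi$.*

*Proof.* A tangent vector at $\chi$ is a linear form
$$m(n,k)\longmapsto i\,n\cdot\xi+\tfrac12\sum_f c_f(k)\dot l_f,$$
with $\xi\in W\otimes\mathbb C$ and $\dot l$ complex. The differentials are the linearizations of (2.1). Their common kernel is invariant under conjugation of $(\xi,\dot l)$, which exchanges the two signs. So the kernel is spanned by real pairs, and it vanishes by Lemma 4. ∎

## 5. Isolating the hyperbolic structure

Consider families of meromorphic functions on $|u|<\epsilon$, indexed by $0<h<\epsilon$. Identify two families if they agree for some smaller $\epsilon$. They form a $\mathcal D$-module that is torsion-free over $R$. Put
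$$\mathcal M=\mathcal DZ,\qquad\hat{\mathcal M}=\hat R\otimes_R\mathcal M=\hat{\mathcal D}Z.$$
Since $\mathcal M$ embeds in a vector space over the fraction field of $R$, flatness shows that $\hat{\mathcal M}$ is torsion-free over $\hat R$.

**Definition.** An operator $E\in\hat{\mathcal D}$ is a *projector* if $\sigma(E)\ne0$ and, for every $m\in\Gamma$,
$$\lambda^mEZ=c_m\,EZ\quad\text{for some }c_m\in\hat R\text{ with }c_m(0,0)=\chi(m).$$
If $E$ is a projector, so is every $\lambda^mE$.

**Proposition 9.** *Projectors exist, and $EZ$ is independent of the projector $E$ up to a unit of $\hat R$.*

The ring $\mathcal D_0=\hat{\mathcal D}/h\hat{\mathcal D}=\mathbb C[[u]][\Gamma]$ is commutative. Let $\mathfrak n\subset\mathcal D_0$ be the kernel of $\sigma$. A *cocycle* is a family $c_m\in\hat R$ satisfying
$$c_m(0,0)=\chi(m),\qquad c_{m+m'}(h,u)=c_m(h,u)\,c_{m'}(h,u+hm).$$
For a cocycle, the operators $\mu^m=c_m^{-1}\lambda^m$ define an action of $\Gamma$ on any $\hat{\mathcal D}$-module.

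**Lemma 10.** *Let $Y$ be a finitely generated $\hat{\mathcal D}$-module without $h$-torsion, with $(Y/hY)_{\mathfrak n}=0$. Then $H^*(\Gamma;Y)=0$ for the action given by any cocycle.*

*Proof.* Since $\Gamma\cong\mathbb Z^r$, Poincaré duality reduces the claim to the vanishing of homology. The ring $\hat{\mathcal D}=\bigoplus_m\mu^m\hat R$ is a free left $\mathbb C[\Gamma]$-module, with coinvariants $\hat R$.

Resolve $Y$ by finitely generated free $\hat{\mathcal D}$-modules and take coinvariants. We obtain a complex $C$ of $\mathbb C[[h]]$-modules computing $H_*(\Gamma;Y)$. Each term is a finite sum of copies of $\hat R$, so it is $h$-adically complete and has no $h$-torsion.

The complex $C/hC$ computes $H_*(\Gamma;Y/hY)$. These homology groups are modules over
$$\mathcal D_0/(\mu^m-1:m\in\Gamma)\cong\mathbb C[[u]],$$
a local ring whose maximal ideal is the image of $\mathfrak n$. They vanish after localization at $\mathfrak n$, so they vanish. Successive approximation in $h$ now shows that $C$ is acyclic. ∎

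*Proof of Proposition 9.*

**Step 1: splitting modulo $h^t$.** The ring $A=\hat{\mathcal M}/h\hat{\mathcal M}$ is a quotient of $\mathcal D_0$ in which the three-term equations hold. By Lemma 8, the ring defined by those equations is étale over $\mathbb C[[u]]$ at $\mathfrak n$. By Hensel's lemma, it has $\mathbb C[[u]]$ as a direct factor at $\mathfrak n$. So $A$ has an idempotent $\varepsilon$ such that $\varepsilon A$ is a quotient of this factor and $((1-\varepsilon)A)_{\mathfrak n}=0$.

Let $A_t$ be the image of $\hat{\mathcal D}$ in the additive endomorphisms of $\hat{\mathcal M}/h^t\hat{\mathcal M}$. The kernel of $A_t\to A_1=A$ is nilpotent, so $\varepsilon$ lifts to an idempotent $\varepsilon_t$. All commutators in $A_t$ lie in $hA_t$. Thus, for $a\in A_t$,
$$\varepsilon_ta(1-\varepsilon_t)=\varepsilon_t[\varepsilon_t,a](1-\varepsilon_t)\in h\,\varepsilon_tA_t(1-\varepsilon_t).$$
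Iterating gives $\varepsilon_tA_t(1-\varepsilon_t)=0$, and similarly $(1-\varepsilon_t)A_t\varepsilon_t=0$. So $\varepsilon_t$ is central, and is therefore the unique idempotent lift.

**Step 2: a quotient of rank at most one.** By Nakayama's lemma, the summand $\varepsilon_t(\hat{\mathcal M}/h^t\hat{\mathcal M})$ is generated over $\hat R$ by $\varepsilon_tZ$. Let $P$ be the inverse limit of these summands. We obtain an exact sequence of $\hat{\mathcal D}$-modules
$$0\to Y\to\hat{\mathcal M}\to P\to0,$$
where $P=\hat R\Phi$, $\Phi$ is the image of $Z$, and $P/hP=\varepsilon A$.

An element of $\hat{\mathcal M}/h^t\hat{\mathcal M}$ killed by $h$ vanishes modulo $h^{t-1}$. So $P$ has no $h$-torsion. Hence $Y/hY=(1-\varepsilon)A$, and Lemma 10 applies to $Y$.

The annihilator $\mathfrak b\subset\hat R$ of $P$ is invariant under the shifts, and $hg\in\mathfrak b$ implies $g\in\mathfrak b$. Taking difference quotients shows that its image in $\mathbb C[[u]]$ is closed under differentiation. That image is therefore zero or the whole ring, and the same follows for $\mathfrak b$. Thus $P=0$ or $P\cong\hat R$.

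**Step 3: existence.** If $P=0$, then $A_{\mathfrak n}=0$. So some $E$ with $\sigma(E)\ne0$ annihilates $Z$, and this $E$ is a projector.

If $P\cong\hat R$, then $\lambda^m\Phi=c_m\Phi$ defines a cocycle. Since $H^1(\Gamma;Y)=0$, the invariant element $\Phi$ lifts to an invariant element $EZ\in\hat{\mathcal M}$. From $E\Phi=\Phi$ we get $\sigma(E)=1$. So $E$ is a projector.

In both cases $\hat{\mathcal M}=\hat R\,EZ\oplus Y$ as $\hat{\mathcal D}$-modules.

**Step 4: uniqueness.** Let $E^*$ be another projector. If $E^*Z\ne0$, its multipliers $c_m^*$ form a cocycle, by torsion-freeness. The $Y$-component of $E^*Z$ is invariant for this cocycle, so it vanishes by Lemma 10. Hence in all cases $E^*Z=g\,EZ$ for some $g\in\hat R$.

If $P=0$, both sides are zero and we may take $g=1$. Otherwise $E^*\Phi=g\Phi$, so $g(0,0)=\sigma(E^*)\ne0$. ∎

## 6. A value preserved by Pachner moves

Let $\mathbb K$ be the space of complex functions of $h$, identified when they agree for almost all $h$. It is a vector space over the field $\mathbb C\{h\}[h^{-1}]$. Consider the subspaces
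$$\mathbb K_0=\{f:\ f=O(h^{-C}e^{-v/h})\text{ for some }C\},$$
$$\mathbb K_\infty=\{f:\ f=O(h^{C}e^{-v/h})\text{ for all }C\}.$$
The quotient $\mathbb A=\mathbb K_0/\mathbb K_\infty$ is a $\mathbb C[[h]]$-module: a formal series acts through any smooth function with that Taylor series.

Fix, once and for all, a $\mathbb C\{h\}[h^{-1}]$-linear map $\Pi:\mathbb K\to\mathbb A$ extending the quotient map. This lets us avoid growth estimates on the intermediate triangulations.

Let $\mathcal M^{\rm reg}\subset\mathcal M$ be the $R$-submodule of families that are holomorphic at $u=0$ for almost all $h$. The map $F\mapsto\Pi(F(0))$ extends to an $\hat R$-linear map
$$\operatorname{ev}:\hat R\otimes_R\mathcal M^{\rm reg}\to\mathbb A,$$
where $u$ acts on $\mathbb A$ as zero. By flatness, the domain is a submodule of $\hat{\mathcal M}$.

Let $E$ be a projector. Apply Lemma 7(b) to the finite set of shifts occurring in $E$. This gives the key fact
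$$EZ=c_{m_1}^{-1}\lambda^{m_1}EZ\ \in\ \hat R\otimes_R\mathcal M^{\rm reg}. \tag{6.1}$$
We can therefore define
$$\mathcal Z(T)=\operatorname{ev}(EZ)\in\mathbb A.$$
By Proposition 9, it is well defined up to a unit of $\mathbb C[[h]]$.

The basis $k_1,\dots,k_r$ does not affect $\mathcal Z(T)$. A change of basis changes $u$ by an integral linear automorphism and multiplies $Z$ by $e^{iq(u)/h}$, for a quadratic form $q$. This factor equals $1$ at $u=0$. Conjugation by it multiplies each $\lambda^m$ by an element of $1+\mathfrak m$, and so takes projectors to projectors.

**Proposition 11.** *For a 2–3 move on our path, $\mathcal Z(T_3)=\mathcal Z(T_2)$ up to a unit.*

*Proof.* Lift the basis of $L_2$ to $L'$. Adjoin $w$ and a vector $k_{\mathsf e}$ with $c_{\mathsf e}(k_{\mathsf e})=1$. This gives a basis of $L_3$ adapted to $W_3$. Write the corresponding variables as $(u',u_w,u_{\mathsf e})$. Integrating first in the direction $w$ and using (3.3) gives
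$$Z_3(u',0,0)=Z_2(u'). \tag{6.2}$$
This computation is valid for an open set of $u'$: take real parts near $(Q/6,Q/6,2Q/3)$ in the three new tetrahedra and near $Q/3$ elsewhere, with the variables in the exponential factor of (4.1) small. Thus (6.2) holds as an identity of meromorphic functions.

A vector $m$ lies in $\Gamma$ exactly when some $k=\sum\kappa_pk_p\in L$ satisfies $\kappa_p=m_p$ for $p>d$ and $k\cdot k_p\equiv m_p\pmod 2$ for $p\le d$. So (2.2) gives
$$m_w\equiv m_{\mathsf e}\pmod2\quad\text{on }\Gamma_3,\qquad\Gamma_3\cap\{m_w=m_{\mathsf e}=0\}=\Gamma_2.$$
Also $\chi_3$ restricts to $\chi_2$, because $\varphi$ preserves the sums around the old edges. Let $\mathcal D'\subset\mathcal D_3$ and $\hat{\mathcal D}'\subset\hat{\mathcal D}_3$ be the subrings that use only shifts in $\Gamma_2$.

Apply (4.4) to the tetrahedron $(a_1,b_1,c_1)$. For a fixed sign, both terms on the right have $(m_w,m_{\mathsf e})=(\pm1,-1)$. Consequently there are $\nu_\pm\in\Gamma_3$ with $(m_w,m_{\mathsf e})=(\pm1,1)$, and $P_\pm\in\mathcal D'$, such that
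$$(\lambda^{\nu_\pm}-P_\pm)Z_3=0,\qquad\sigma(\lambda^{\nu_\pm}-P_\pm)=0. \tag{6.3}$$
Moreover, $\Gamma_3=\Gamma_2\oplus\mathbb Z\nu_+\oplus\mathbb Z\nu_-$.

Take a projector $E$ for $T_3$. After multiplying it on the left by a shift, we may assume that only nonnegative powers of $\lambda^{\nu_+}$ and $\lambda^{\nu_-}$ occur. Since $\lambda^{\nu_\pm}\mathcal D'=\mathcal D'\lambda^{\nu_\pm}$, we can eliminate these powers one at a time using (6.3). This changes neither $EZ_3$ nor $\sigma(E)$. So we may assume $E\in\hat{\mathcal D}'$.

Put $\mathcal M'=\mathcal D'Z_3$. By (6.2), restriction to $u_w=u_{\mathsf e}=0$ defines a map $\mathcal M'\to\mathcal M_2$ that commutes with the shifts in $\Gamma_2$. It extends to $\hat R_3\otimes\mathcal M'$, which is a submodule of $\hat{\mathcal M}_3$ by flatness. Restricting the equations $\lambda^mEZ_3=c_mEZ_3$, for $m\in\Gamma_2$, shows that the restriction of $E$ is a projector for $T_2$.

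Flat base change preserves intersections. So (6.1) gives
$$EZ_3\in\hat R_3\otimes(\mathcal M'\cap\mathcal M_3^{\rm reg}).$$
An element of $\mathcal M'\cap\mathcal M_3^{\rm reg}$ restricts to an element of $\mathcal M_2^{\rm reg}$ with the same value at the origin. The two evaluations therefore agree. ∎

**Proposition 12.** *$\mathcal Z(T)\ne0$.*

*Proof.* By Proposition 11 it suffices to treat $T_0$, where $\gamma$ is positive and $V(\gamma)=v$. Fix $m=m(n,k)\in\Gamma$. For small $h$, we have $hm\in\Omega_h$ and can take $s^0=0$.

Write $\sum_{p\le d}s_pk_p=iy$, with $y\in W\otimes\mathbb R$. By (3.4), the integrand of $Z(hm)$ is
$$e^{-V(\gamma+iy)/h}\;e^{i\sum_{p\le d}m_ps_p}\prod_j\big(2\sin(\gamma_j+iy_j)\big)^{\gamma_j/\pi+k'_j-1/2}\;e^{O(h(1+|y|))},$$
where $k'=\sum_{p>d}m_pk_p\equiv k\pmod W$.

Within each tetrahedron, $\sin\gamma_j$ is proportional to $\tau_j$. Hence $y=0$ is a critical point of $V(\gamma+iy)$ on $W\otimes\mathbb R$. Its Hessian there is the positive definite form $\sum y_j^2\cot\gamma_j$. By Lemma 5 and (3.5), its real part has a unique minimum at $0$ and grows linearly. Laplace's method gives
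$$Z(hm)=\big(C\chi(m)+o(1)\big)e^{-v/h},$$
with $C>0$ independent of $m$. So $\operatorname{ev}(EZ)$ is represented by $(C\sigma(E)+o(1))e^{-v/h}$, which is nonzero in $\mathbb A$. ∎

## 7. Proof of Theorem 1

Let $\Sigma$ be the set of $\beta\in[0,\pi]^{3N}$ with sum $\pi$ in each tetrahedron, with no condition at the edges. Put $\ell(k)=-\sum_jk_j\log\tau_j$.

**Proposition 13.** *Let $\theta$ be an angle structure on $T$ with $V(\theta)\ge v$. Then $V(\theta)=v$, and*
$$V(\beta)\le V(\theta)+\ell(\beta-\theta)\qquad\text{for all }\beta\in\Sigma. \tag{7.1}$$

*Proof.* Suppose that one of the conclusions fails. Then there are $k\in2L$ and $\eta,t_0>0$ such that $\theta+t_0k$ is strictly positive and
$$V(\theta+tk)\ge v+t(\ell(k)+2\eta)\qquad(0\le t\le t_0). \tag{7.2}$$
If $V(\theta)>v$, this follows from continuity. If $V(\theta)=v$ and (7.1) fails at $\beta$, perturb $\beta$ so that it is strictly positive and $\beta-\theta$ is a positive multiple of a vector in $2L$. Then (7.2) follows from the concavity of $V$.

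We will deduce that $\mathcal Z(T)=0$, contrary to Proposition 12.

**A bound along a ray.** Put $m_0=m(0,k)$, so that $\chi(m_0)=e^{-\ell(k)}$. Let $E$ be a projector, and let $\Delta$ be the finite set of shifts occurring in $E$ or in $\lambda^{m_0}E$.

Take $m=m(n,k')\in\Delta$. Since $\theta-\gamma\in W\otimes\mathbb R$, at $u=h(m+qm_0)$ we can choose the contour in (4.1) so that
$$\operatorname{Re}x=\frac Q\pi\theta+h(k'+qk).$$
On this contour, the exponential factor in (4.1) is at most $e^{C|\operatorname{Im}x|}$ in modulus, with $C$ independent of $q$ and $h$.

We have $k_j>0$ whenever $\theta_j=0$. So there is a constant $q_0$ such that Lemma 6 applies to every tetrahedron, with $K>C$, for $q_0\le q\le2h^{-1/2}$ and small $h$. These points $u$ therefore lie in $\Omega_h$. Also
$$V(\operatorname{Re}x)=V(\theta+hqk)+O(h\log(1/h)).$$
Replace $E$ by $\lambda^{q_0m_0}E$ and translate $\Delta$ accordingly. Lemma 6 and (7.2) now give a constant $C_1$ such that
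$$|Z(h(m+qm_0))|\le h^{-C_1}e^{-v/h}e^{-q(\ell(k)+2\eta)}\qquad(m\in\Delta,\ 0\le q\le h^{-1/2}). \tag{7.3}$$
In particular, for $m\in\Delta$ the function $\lambda^mZ$ lies in $\mathcal M^{\rm reg}$, and its value at $0$ lies in $\mathbb K_0$.

**Comparison with the projector equation.** Fix an integer $B\ge1$. Let $E_B$ and $c$ be the truncations of $E$ and $c_{m_0}$ modulo $\mathfrak m^B$, and put $F=E_BZ$. Let $\mathcal M_\Delta$ be the $R$-span of the $\lambda^mZ$ with $m\in\Delta$. The projector equation and faithful flatness give
$$(\lambda^{m_0}-c)F\in\mathcal M_\Delta\cap\mathfrak m^B(\hat R\otimes\mathcal M_\Delta)=\mathfrak m^B\mathcal M_\Delta .$$
This is a relation between actual meromorphic functions.

Evaluate it at $u=hqm_0=O(h^{1/2})$, and write $F_q=F(hqm_0)$. For small $h$ we have $|c|\ge e^{-\ell(k)-\eta}$ at these points. By (7.3),
$$|F_q|\le e^{\ell(k)+\eta}\Big(|F_{q+1}|+O\big(h^{B/2-C_1}e^{-v/h}e^{-q(\ell(k)+2\eta)}\big)\Big),$$
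uniformly in $q$. Iterate up to $q=\lfloor h^{-1/2}\rfloor$, and bound the last $F_q$ by (7.3). The errors form a geometric series with ratio $e^{-\eta}$, so
$$F_0=O\Big(h^{-C_1}e^{-v/h}\big(h^{B/2}+e^{-\eta/\sqrt h}\big)\Big).$$

A representative of $\operatorname{ev}(EZ)$ differs from $F_0$ by $O(h^{B-C_1}e^{-v/h})$. Since $B$ is arbitrary and $C_1$ does not depend on $B$, we conclude that $\mathcal Z(T)=0$. ∎

Proposition 13 proves the inequality $V(\theta)\le v$.

**The equality case.** For a positive triple $\tau$, consider the function
$$V(\beta)+\sum_j\beta_j\log\tau_j$$
on nonnegative triples $\beta$ with sum $\pi$. It is concave, and strictly concave in the interior. An interior point is critical exactly when $\sin\beta_j$ is proportional to $\tau_j$.

If $\tau$ satisfies the strict triangle inequalities, the unique maximizer is therefore the angle vector of the triangle with sides $\tau$. If instead $\tau_3\ge\tau_1+\tau_2$, there is no interior critical point. Since $V=0$ on the boundary, the unique maximizer is then $(0,0,\pi)$.

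Now suppose $V(\theta)=v$. By (7.1), $\theta$ maximizes this function in every tetrahedron. So $\theta$ is the vector of unsigned dihedral angles of the straightened tetrahedra.

Let $v_t$ be the signed volumes of these tetrahedra. Their sum is unchanged by 2–3 moves, by the five-term relation, so it equals $v$. Thus
$$\sum_t|v_t|=V(\theta)=v=\sum_tv_t.$$
No tetrahedron is negatively oriented, and $T$ is weakly geometric. Conversely, the dihedral angles of a weakly geometric triangulation have volume $\sum_t v_t=v$. This proves Theorem 1. ∎

*Proof of Corollary 2.* The description of the maximizers just given shows that the extended function is
$$H(l)=\max_{\beta\in\Sigma}\Big(2V(\beta)+\sum_f\big(c_f(\beta)-2\pi\big)l_f\Big).$$
It is convex and $C^1$, with gradient $-(K_f)$. A convex function decreases to its infimum along its negative gradient flow. By the minimax theorem, $\inf H$ is twice the maximum of $V$ over angle structures, or $-\infty$ if there are none. Now apply Theorem 1. ∎
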